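# Krein's theorem for the cubic string and soliton resolution for the Degasperis–Procesi equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the inverse spectral problem for the cubic string with a general mass distribution, a question left open by Lundmark and Szmigielski in 2005. The Weyl function gives a homeomorphism from cubic strings onto Stieltjes functions. We also prove soliton resolution for the Degasperis–Procesi equation: every global classical solution with integrable momentum converges to a sum of peakons and antipeakons, with explicit speeds and phases. The proofs use the Nikishin structure that Bertola, Gekhtman and Szmigielski found for Cauchy biorthogonal polynomials.

## 1. Introduction

### 1.1 The cubic string

Krein's theorem puts ordinary strings $-f''=zgf$, with arbitrary mass distribution $g$, in bijection with Stieltjes functions. Its uniqueness part rests on de Branges's theory for selfadjoint problems [DM]. The *cubic string* is the non-selfadjoint equation
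$$-f'''=z\,g\,f. \tag{1.1}$$

Lundmark and Szmigielski [LS] solved its inverse problem for finitely many point masses. They wrote: "It may be expected that Krein's solution of the inverse spectral problem in the case of a string with a general mass distribution also admits a generalization to the cubic string, but we have not endeavored to address that question here."

Later work treats other boundary conditions and dual strings, again for discrete masses [BGS2, C]. The inverse theory of higher-order operators [Y, B] applies after a Liouville transformation, which requires a positive density with some smoothness. To my knowledge, uniqueness was open even for finite measures $g$.

A **string** is a pair $(L,\nu)$, where $0<L\le\infty$ and $\nu$ is a positive measure on $[0,L)$ that is finite on compact sets. Its mass distribution is $g=2\nu/y$. Put $M(y)=\nu([0,y])$ for $y<L$ and $M(y)=\infty$ for $y\ge L$. Strings **converge** if $M_n(y)\to M(y)$ at every $y>0$ other than $L$ and the atoms of $\nu$.

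Define two solutions of (1.1) by
$$\varphi(y,z)=y^2-z\!\int_{[0,y]}\!(y-s)^2\frac{\varphi(s,z)}{s}\,d\nu(s),\qquad \theta(y,z)=y-z\!\int_{[0,y]}\!(y-s)^2\frac{\theta(s,z)}{s}\,d\nu(s),$$
with $\varphi/s=0$ and $\theta/s=1$ at $s=0$. The **Weyl function** is
$$m(z)=-\lim_{y\uparrow L}\frac{\theta(y,z)}{z\,\varphi(y,z)},\qquad z<0 .$$

**Theorem A.** *The map $(L,\nu)\mapsto m$ is a bijection from the set of strings onto the set of Stieltjes functions*
$$m(z)=m_\infty+\int_{[0,\infty)}\frac{d\mu(\lambda)}{\lambda-z},\qquad m_\infty\ge0,\quad \mu\geq 0,\quad \int\frac{d\mu(\lambda)}{1+\lambda}<\infty .$$
*A sequence of strings converges to a given string if and only if the Weyl functions converge pointwise on $(-\infty,0)$ to its Weyl function. Moreover $m_\infty=\nu(\{0\})$ and $\mu(\{0\})=1/L$.*

In particular, every spectral type occurs. The problem of [LS] is, after a reflection, the case $L=2$, and their Weyl function is $-2zm(z)$.

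### 1.2 The Degasperis–Procesi equation

The cubic string is the spectral problem of the Degasperis–Procesi equation [DHH]
$$u_t+\partial_x\left(\tfrac12u^2+\tfrac34e^{-|x|}*u^2\right)=0 .\tag{1.2}$$
Its solitons are the peakons $ce^{-|x-ct|}$, called antipeakons when $c<0$. Write $\omega=\frac12(u-u_{xx})$ for the momentum, so that $u=e^{-|x|}*\omega$. We consider finite signed measures satisfying

**(S)** for some $x_*\in[-\infty,\infty]$, we have $\omega\le0$ on $(-\infty,x_*)$ and $\omega\ge0$ on $(x_*,\infty)$.

For data in $H^s$ with $s>5/2$, the classical solution is global if and only if (S) holds. Sufficiency is due to Liu and Yin [LY]. Necessity is a recent result of Luo, Ye and Yin [LYY, Theorem 1.1].

Long-time behaviour was known for finite sums of peakons [LS] and for small perturbations of special solutions. The perturbative results include orbital stability of peakons [LL], their asymptotic stability [M], and orbital and asymptotic stability of the antipeakon–peakon profile [KM, K]. The Riemann–Hilbert method of [BS] requires a nonzero background. Resolution for large data was known for the Camassa–Holm equation, whose spectral problem is selfadjoint, by work of Eckhardt and Teschl [ET1, ET2].

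Let $\kappa(x)=(1-e^{-x})^2$ for $x>0$ and $\kappa(x)=0$ otherwise. Define the entire function
$$A_\omega(z)=1+\sum_{p\ge1}(-z)^p\int\kappa(x_2-x_1)\cdots\kappa(x_p-x_{p-1})\,d\omega(x_1)\cdots d\omega(x_p).$$
A *solution* of (1.2) means a weak solution that, for every $T$, is Lipschitz on $\mathbb R\times[0,T]$ and belongs to $L^\infty(0,T;L^2)$.

**Theorem B.** *Let $\omega_0$ be a finite signed measure satisfying (S), and let $u$ be the unique solution with $u(0)=e^{-|x|}*\omega_0$. Then*
$$A_{\omega_0}(z)=\prod_{c\in\mathcal C}(1-cz),$$
*where the $c\in\mathcal C$ are distinct nonzero real numbers with $\sum|c|<\infty$. There are real numbers $a_c$ such that, for every $s<3/2$,*
$$\lim_{t\to+\infty}\Big\|u(\cdot,t)-\sum_{c\in\mathcal C}c\,e^{-|\,\cdot\,-ct-a_c|}\Big\|_{H^s}=0 .$$
*For $c>0$, with the norming constant $b_c>0$ defined in Section 5,*
$$e^{a_c}=b_c\prod_{c'\in\mathcal C,\ c'>c}\frac{(c'-c)^2}{c\,(c'+c)} .\tag{1.3}$$
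*The phases for $c<0$ follow from the symmetry $u(x,t)\mapsto-u(-x,t)$. If $\omega_0\ge0$, the same conclusion holds as $t\to-\infty$, with the product taken over $c'<c$.*

The convergence holds in particular in $H^1$ and uniformly. By [LYY], the theorem covers every global classical solution with $u_0-u_0''\in L^1$. It does not treat solutions continued past wave breaking.

**Corollary C.** *The map $\omega_0\mapsto(c,b_c)_{c\in\mathcal C}$ is a bijection from the measures $\omega_0\ge0$ with $\int(1+e^x)\,d\omega_0<\infty$ onto the families with distinct $c>0$, $b_c>0$ and $\sum c(1+b_c)<\infty$. Within this class, a solution is determined by its outgoing train of peakons.*

### 1.3 Method

In [BGS1], a Cauchy biorthogonal polynomial is the first member of a chain of three functions. The jump of the second function on $\mathbb R_+$ is a positive measure times the first. The jump of the third on $\mathbb R_-$ is a reflected measure times the second. The chains at $z$ and $-z$ are in perfect duality.

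We use this chain at a fixed point of the string instead of at a fixed degree. The product of its three members gives a positive sum rule (Lemma 2). The duality gives the derivative of the inverse spectral map (Lemma 3). Together they yield estimates independent of the number of masses, which replace de Branges's theory.

The first link of the chain also gives a coupling relation that locates the peakons. The idea of passing to the limit in such a relation comes from [ET2].

## 2. The Weyl function

Primes denote spatial derivatives, and we often write $\varphi(z)$ for $\varphi(y,z)$.

A string is **finite** if $L=\infty$ and $\nu=\sum_{k=1}^n\nu_k\delta_{y_k}$ with $0<y_1<\dots<y_n$, $\nu_k>0$ and $n\ge0$. Every string is a limit of finite strings: discretize $\nu$, and add a large atom at $L$ if $L<\infty$.

For finitely many masses, of either sign, differentiation gives two rules.

* If $f$ and $h$ solve (1.1) with parameter $z$, then $f'h-fh'$ solves it with parameter $-z$.
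* If $f$ has parameter $z$ and $h$ has parameter $-z$, then $\langle f,h\rangle=\frac12(f''h-f'h'+fh'')$ is independent of $y$.

For any string, $\varphi/y$ and $\theta/y$ solve Volterra equations with the continuous kernel $(y-s)_+^2/y$. By the Neumann series, $\varphi$ and $\theta$ are entire in $z$ and locally bounded in terms of $y$ and $M(y)$. They also converge, for $y<L$, when the strings converge. Explicitly, with $s_{p+1}=y$,
$$\varphi(y,z)=y^2\sum_{p\ge0}(-z)^p\int_{0<s_1<\dots<s_p<y}\ \prod_{i=1}^p s_i\Big(1-\frac{s_i}{s_{i+1}}\Big)^2d\nu(s_i).$$
Hence $\varphi(y,-r)/y^2$ is at least $1$ and nondecreasing in $y$ for $r>0$.

Since $s_i(1-s_i/s_{i+1})^2\le4(\sqrt{s_{i+1}}-\sqrt{s_i})^2$, the integrand is at most $(4y/p^2)^p$. The $p$th integral is therefore at most $(4yM(y))^p/p!^3$, which gives
$$|\varphi(y,z)|\le\varphi(y,-r)\le y^2\exp\big(3(4yM(y)r)^{1/3}\big),\qquad |z|\le r. \tag{2.1}$$

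For finite strings, the first rule gives $\varphi'(z)\theta(z)-\varphi(z)\theta'(z)=\varphi(-z)$. Thus $(\theta/\varphi)'=-\varphi(-z)/\varphi(z)^2$ for $z<0$. The integrated form of this identity extends to all strings by approximation. So the limit defining $m$ exists, and for $0<y<L$ and $r>0$,
$$r\,m(-r)=\frac{\theta(y,-r)}{\varphi(y,-r)}-\int_y^L\frac{\varphi(s,r)}{\varphi(s,-r)^2}\,ds. \tag{2.2}$$
The integrand has modulus at most $1/\varphi(s,-r)\le s^{-2}$.

Put $\chi=\theta+zm\varphi$. Dominated convergence in (2.2), and the inequality $\varphi(s,-r)\ge(s/y)^2\varphi(y,-r)$ for $s\ge y$, give respectively
$$\lim_{r\downarrow0}r\,m(-r)=\frac1L,\qquad|\chi(y,-r)|\le y. \tag{2.3}$$

**Lemma 1.**

(a) *If strings converge, their Weyl functions converge pointwise.*

(b) *A sequence of strings with $m_n(-1)$ bounded has a convergent subsequence.*

*Proof.* (a) Fix $y<L$ in (2.2) and extend the integrands by zero beyond $L_n$. They converge for $s<L$. They tend to zero for $s>L$, because either $s\ge L_n$ or
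$$\varphi_n(s,-r)\ge r\int(s-t)_+^2\,t\,d\nu_n(t)\to\infty .$$
Dominated convergence applies.

(b) For a finite string put $F(s)=\int(1-t/s)_+^2\,t\,d\nu(t)$. This function is nondecreasing, and $\varphi(s,-1)\ge s^2(1+F(s))$. Letting $y\downarrow0$ in (2.2) gives
$$m(-1)\ge\int_0^\infty\frac{F(s)}{1+F(s)}\,\frac{ds}{s^2}.$$
If $F(2y)\ge1$, the right side is at least $1/(4y)$. Otherwise it is at least
$$\frac12\int_0^{2y}\frac{F(s)}{s^2}\,ds=\frac16\int\Big(1-\frac t{2y}\Big)_+^3d\nu(t)\ge\frac{M(y)}{48}.$$
By (a), the inequality $m(-1)\ge\min\{1/(4y),M(y)/48\}$ extends to all strings. Thus $M_n(y)$ is bounded for some $y>0$, and Helly's theorem applies. ∎

## 3. Finite strings

Let $\eta(y,z)$ be the solution equal to $1$ for $y\ge y_n$:
$$\eta(y,z)=1+z\int(s-y)_+^2\,\frac{\eta(s,z)}{s}\,d\nu(s).$$
Put $A(z)=\eta(0,-z)$ and $B(z)=\eta'(0,-z)$. Evaluating the pairings with $\eta(-z)$ at $0$ and at $\infty$ gives
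$$\langle\varphi(z),\eta(-z)\rangle=A=\tfrac12\varphi''(\infty),\qquad\theta''(\infty)=-B,\qquad m=\frac{B}{2zA}.$$
In particular $\chi''(\infty)=0$. Comparing initial data at $y=0$ gives
$$\varphi'(-z)\eta(-z)-\varphi(-z)\eta'(-z)=2A(z)\theta(z)+B(z)\varphi(z). \tag{3.1}$$
The right side equals $2A\chi$. Both (3.1) and the pairing formula for $A$ hold for masses of either sign.

We quote two facts from [LS], using the coordinate $y=e^{-x}$ in the first. See Corollary 2.23, Section 3 and Theorem 4.16 there, or the summary in [C, §3.1].

**(F1)** The polynomial $A$ has $n$ simple positive zeros $\lambda_j$, and $m(z)=\sum b_j/(\lambda_j-z)$ with $b_j>0$. Every such sum comes from exactly one finite string, given by
$$y_k=\frac{V_{k-1}}{U_k},\qquad y_k\nu_k=\frac{U_k^2V_{k-1}^2}{W_kW_{k-1}},\qquad U_k=\sum_{|I|=k}\ \prod_{i\in I}b_i\prod_{\substack{i,j\in I\\ i<j}}\frac{(\lambda_i-\lambda_j)^2}{\lambda_i+\lambda_j}.$$
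Here $V_k$ is $U_k$ with $b_i$ replaced by $\lambda_ib_i$, and $U_0=V_0=W_0=1$. The quantity $W_k=U_kV_k-U_{k+1}V_{k-1}$ is $2^k$ times a minor of the Cauchy bimoment matrix, and it is positive for $k\le n$.

**(F2)** For $y>y_n$, the polynomial $\varphi(y,\cdot)$ has $n$ simple positive zeros. Both $\varphi'/\varphi$ and $\varphi''/\varphi$ have positive residues at these zeros.

By (F1), for fixed $\lambda_j$ the string depends smoothly on positive $b_j$. It depends continuously on nonnegative $b_j$. Indeed, if exactly $n'$ weights have positive limits, then the first $n'$ atoms converge to those of the limiting string and the others escape to infinity.

Define $\psi(y,z)=\eta(y,z)/A(-z)$. The three solutions $\varphi,\chi,\psi$ equal $y^2,y,1$ at $z=0$. The poles of $\chi(z)$ and $\psi(-z)$ lie at the $\lambda_j$, where
$$\chi(z)=\frac{\lambda_jb_j\,\varphi(\lambda_j)}{\lambda_j-z}+O(1),\qquad\psi(-z)=\frac{2\lambda_jb_j\,\chi(-\lambda_j)}{\lambda_j-z}+O(1). \tag{3.2}$$
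The first formula is immediate. For the second, note that $\eta(-\lambda_j)-B(\lambda_j)\chi(-\lambda_j)$ vanishes to second order at $y=0$, so it is a multiple of $\varphi(-\lambda_j)$. Its second derivative vanishes at infinity and $A(-\lambda_j)>0$, so it is zero. Now use $B/A=2zm$. The relations (3.2) are the chain described in §1.3.

Fix $y\in(y_k,y_{k+1})$, where $y_0=0$ and $y_{n+1}=\infty$. The leading terms in $z$ of $\varphi$, $\eta$ and $A$ are positive multiples of
$$(-z)^k(y-y_k)^2,\qquad z^{n-k}(1-y/y_{k+1})^2,\qquad(-z)^n .$$
Together with (3.1), this gives, as $z\to\infty$,
$$\varphi\sim\alpha_1(-z)^k,\qquad\chi\sim\alpha_2(-1)^k,\qquad\psi\sim\alpha_3z^{-k},\qquad\text{with }\alpha_i>0. \tag{3.3}$$

Put $K(y,\lambda)=\varphi(y,\lambda)\chi(y,-\lambda)$.

**Lemma 2.** *For $0<y<Y$,*
$$\sum_j\frac{b_j|K(y,\lambda_j)|}{\sqrt{1+\lambda_j}}\le C,$$
*where $C$ depends only on $y$, $Y$ and an upper bound for $M(Y)$.*

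*Proof.* Suppose first that $y$ is not an atom. By (3.3), the rational function $R=\varphi\chi\psi$ has a finite limit $R(\infty)>0$. By (3.2),
$$R(z)=R(\infty)+\sum_j\lambda_jb_j\left(\frac{\varphi(\lambda_j)^2\psi(\lambda_j)}{\lambda_j-z}+\frac{2\varphi(-\lambda_j)\chi(-\lambda_j)^2}{\lambda_j+z}\right).$$
Both $\psi(\lambda_j)$ and $\varphi(-\lambda_j)$ are positive. Set $z=0$ and apply the arithmetic–geometric mean inequality:
$$2\sqrt2\sum_jb_j|K(y,\lambda_j)|\sqrt{\varphi(y,-\lambda_j)\psi(y,\lambda_j)}\le y^3 .$$
By continuity this holds for all $y$.

It remains to show that $p(y)q(y)\ge c/(1+r)$ for $p=\varphi(\cdot,-r)$ and $q=\psi(\cdot,r)$. We have $q>0$, $q'\le0$, and $q''$ is nonnegative and nonincreasing.

The function $p'^2-2pp''$ vanishes at $0$ and has derivative $-2rgp^2\le0$. The function $q'^2-2qq''$ vanishes at $\infty$ and has derivative $2rgq^2\ge0$. So both are nonpositive, and $|p'q'|\le p''q+pq''$. Since $\langle p,q\rangle=1$, we obtain
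$$p''q+pq''\ge1 .$$

Taylor's formula gives $q(y)\ge\frac12(Y-y)^2q''(Y+)$. The integral equations and the monotonicity of $p(s)/s^2$ and $q(s)$ then give
$$p''(y)\le2p(y)\Big(\frac1{y^2}+\frac{rM(Y)}y\Big),\qquad q''(y)\le2q(y)\Big(\frac1{(Y-y)^2}+\frac{rM(Y)}y\Big).$$
The lower bound for $pq$ follows. ∎

For $0<\xi<\zeta<L$ define
$$G=\int\frac{(1-s/\zeta)_+^4-(1-s/\xi)_+^4}{s}\,d\nu(s).$$
The integrand extends continuously to $s=0$ with value $\gamma=4/\xi-4/\zeta$. Hence $G$ is continuous under convergence of strings.

These numbers determine $\nu$. Indeed $\partial_\zeta G=4\zeta^{-5}\int(\zeta-s)_+^3\,d\nu(s)$, and the third derivative of the last integral is $6M(\zeta)$.

**Lemma 3.** *Vary the weights $b_j>0$ of a finite string smoothly, keeping the $\lambda_j$ fixed. Then*
$$\dot G=\sum_j\dot b_j\,D(\lambda_j),\qquad D(\lambda)=\frac1\lambda\left(\gamma+\frac{4K(\zeta,\lambda)}{\zeta^4}-\frac{4K(\xi,\lambda)}{\xi^4}\right).$$

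*Proof.* Fix $y$ that is not an atom, and consider
$$N(z)=\dot\varphi(z)\psi(-z)-2\dot\chi(z)\chi(-z)+\dot\psi(z)\varphi(-z).$$
By (3.3), this rational function is bounded at infinity. Compute its principal parts from (3.2). The terms containing $\dot\varphi(\lambda_j)$ cancel at $\lambda_j$, and those containing $\dot\chi(-\lambda_j)$ cancel at $-\lambda_j$. What remains is
$$N(z)=N(\infty)-2\sum_j\lambda_j\dot b_jK(y,\lambda_j)\Big(\frac1{\lambda_j-z}-\frac1{\lambda_j+z}\Big).$$
Therefore $\partial_zN(0)=-4\sum\dot b_jK(y,\lambda_j)/\lambda_j$.

On the other hand, $m(0)=\int d\nu$, and the coefficients of $z$ in $\varphi,\chi,\psi$ are
$$\varphi_1=-\!\int(y-s)_+^2\,s\,d\nu,\qquad\chi_1=\int\big(y^2-(y-s)_+^2\big)d\nu,\qquad\psi_1=\int\frac{(s-y)_+^2-s^2}{s}\,d\nu .$$
Checking $s<y$ and $s>y$ separately shows that $\varphi_1-2y\chi_1+y^2\psi_1=-H(y)$, where
$$H(y)=\int\frac{(y-s)_+^4-y^4+4y^3s}{s}\,d\nu(s).$$
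The dotted functions vanish at $z=0$, so $\partial_zN(0)=-\dot H(y)$. Thus
$$\dot H(y)=4\sum_j\dot b_j\,\frac{K(y,\lambda_j)}{\lambda_j}.$$
Both sides are continuous in $y$, so this holds for all $y>0$. Finally, $G=H(\zeta)/\zeta^4-H(\xi)/\xi^4+\gamma\,m(0)$ and $m(0)=\sum b_j/\lambda_j$. ∎

## 4. Proof of Theorem A

We use standard facts about Stieltjes functions. They are closed under finite pointwise limits on $(-\infty,0)$. Such convergence is equivalent to weak convergence of the measures $\mu/(1+\lambda)+m_\infty\delta_\infty$ on $[0,\infty]$. The sums in (F1) are dense.

By Lemma 1(a), every Weyl function is a Stieltjes function. By (F1) and Lemma 1, every Stieltjes function is a Weyl function.

Suppose for the moment that injectivity is known. Then Lemma 1 gives continuity of the inverse, and (2.3) gives $\mu(\{0\})=1/L$. Adding $a\delta_0$ to $\nu$ replaces $\theta$ by $\theta-za\varphi$, so it adds $a$ to $m$. With bijectivity, this gives $m_\infty=\nu(\{0\})$.

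It remains to prove injectivity. Let strings $S^0$ and $S^1$ have the same Weyl function $m$, with measure $\mu$. By (2.3) they have the same length $L$. Choose finite strings $S^i_n\to S^i$, with Weyl functions $m_n^i$ and measures $\mu_n^i$. Fix $0<\xi<\zeta<Y<L$.

**Step 1: an a priori bound.** We claim there are $n_0$ and $C_0$ such that $M(Y)\le C_0$ for every finite string whose Weyl function is at most $\max(m_n^0,m_n^1)$ on $(-\infty,0)$ for some $n\ge n_0$.

Otherwise, Lemma 1 produces a limit string of length $\hat L\le Y$ with Weyl function $\hat m\le m$. Then (2.3) gives $1/\hat L\le1/L$, a contradiction.

From now on $n\ge n_0$, and all strings below satisfy this bound. Fix $\Lambda\ge1$ with $\mu(\{\Lambda\})=0$. Constants $C$ do not depend on $n$ or $\Lambda$. Let $T_n^i$ be the finite string with measure $\mu_n^i|_{[0,\Lambda]}$, and put
$$J_n^i=\int_{(\Lambda,\infty)}\frac{d\mu_n^i(\lambda)}{\lambda}\le 2m_n^i(-1)\le C .$$

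**Step 2: removing the high spectrum.** We claim that
$$|G(S_n^i)-G(T_n^i)-\gamma J_n^i|\le C\Lambda^{-1/6}. \tag{4.1}$$
Multiply the weights above $\Lambda$ by $e^{-\tau}$, for $0\le\tau<\infty$. This path joins $S_n^i$ to $T_n^i$. By Lemma 3, it suffices to bound $\int_0^\infty I(\tau)\,d\tau$ for $y\in\{\xi,\zeta\}$, where
$$I(\tau)=\sum_{\lambda_j>\Lambda}\frac{e^{-\tau}b_j\,|K_\tau(y,\lambda_j)|}{\lambda_j}$$
and $K_\tau$ belongs to the string at parameter $\tau$.

Lemma 2, applied to that string, gives $I(\tau)\le C\Lambda^{-1/2}$.

For a second bound, split the sum at a level $X>0$. Use Lemma 2 above $X$, and (2.1) and (2.3) below $X$. This gives
$$I(\tau)\le CX^{-1/2}+Ce^{-\tau}e^{C_1X^{1/3}}J_n^i .$$
The choice $X=(\tau/2C_1)^3$ yields $I(\tau)\le C\tau^{-3/2}$. Since
$$\int_0^\infty\min(\Lambda^{-1/2},\tau^{-3/2})\,d\tau=3\Lambda^{-1/6},$$
the claim (4.1) follows.

**Step 3: comparing the low spectra.** Join the measures of $T_n^0$ and $T_n^1$ by a segment, with Weyl functions $m_t$ for $0\le t\le1$. By Lemma 3,
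$$G(T_n^1)-G(T_n^0)=\int_0^1\int_{[0,\Lambda]}D_t\,d(\mu_n^1-\mu_n^0)\,dt. \tag{4.2}$$
Substituting $\chi(-\lambda)=\theta(-\lambda)-\lambda m_t(-\lambda)\varphi(-\lambda)$ gives $D_t(\lambda)=E_1(\lambda)+\lambda^2m_t(-\lambda)E_2(\lambda)$, where
$$E_1=\frac1\lambda\left(\gamma+4\Big[\frac{\varphi(y,\lambda)\theta(y,-\lambda)}{y^4}\Big]_{y=\xi}^{y=\zeta}\right),\qquad E_2=-\frac4{\lambda^2}\Big[\frac{\varphi(y,\lambda)\varphi(y,-\lambda)}{y^4}\Big]_{y=\xi}^{y=\zeta}.$$
Both functions are entire: the numerator of $E_1$ vanishes at $0$, and that of $E_2$ is even and vanishes at $0$. By Step 1 they are locally bounded, uniformly in $n$ and $t$.

For $0<\lambda\le\Lambda$ and $\sigma>0$,
$$0\le\partial_\lambda\frac{\lambda^2}{\lambda+\sigma}\le\frac{2\Lambda}{1+\sigma}.$$
So $\lambda^2m_t(-\lambda)$ has Lipschitz constant at most $2\Lambda m_t(-1)\le C\Lambda$ on $[0,\Lambda]$. For fixed $\Lambda$, the functions $D_t$ are therefore uniformly bounded and equicontinuous there.

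Both measures $\mu_n^i|_{[0,\Lambda]}$ converge weakly to $\mu|_{[0,\Lambda]}$. Hence (4.2) tends to zero as $n\to\infty$.

**Step 4: conclusion.** Both $J_n^0$ and $J_n^1$ tend to $m_\infty+\int_{(\Lambda,\infty)}d\mu/\lambda$. Steps 2 and 3 therefore give
$$|G(S^0)-G(S^1)|\le C\Lambda^{-1/6}.$$
Let $\Lambda\to\infty$. Since $\xi<\zeta<L$ were arbitrary, $S^0=S^1$. ∎

## 5. Spectral theory on the line

Let $\omega$ be a finite signed measure with total variation $\|\omega\|$, and write $A=A_\omega$. Define
$$f_+(x,z)=1+\sum_{p\ge1}(-z)^p\int\kappa(x_1-x)\kappa(x_2-x_1)\cdots\kappa(x_p-x_{p-1})\,d\omega(x_1)\cdots d\omega(x_p).$$
Define $f_-$ in the same way, with every argument of $\kappa$ negated. Put
$$P(x,z)=2f_+(x,-z)f_-(x,z)-f_+'(x,-z)f_-(x,z)+f_+(x,-z)f_-'(x,z).$$

The following properties are read off from the series.

* The functions $A$, $f_\pm$, $f_\pm'$ are bounded by $e^{|z|\|\omega\|}$. Also $|A(z)|,|f_\pm(x,z)|\le A_{|\omega|}(-|z|)$.
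* We have $f_\pm\to1$ as $x\to\pm\infty$ and $f_\pm\to A$ as $x\to\mp\infty$, while $f_\pm'\to0$ at both ends. Thus $P(-\infty,z)=2A(-z)$.
* All these functions converge locally uniformly when $\omega_n\to\omega$ *tightly*, meaning vaguely with $|\omega_n|$ bounded and tight.
* The *reflection* $\omega(E)\mapsto-\omega(-E)$ preserves (S). It replaces $A(z)$ by $A(-z)$ and $f_\pm(x,z)$ by $f_\mp(-x,-z)$.

Suppose $\omega$ has finite support. Under $y=e^{-x}$ and $d\omega=y\,d\nu$, we have $\varphi(y,z)=y^2f_+(x,z)$ and $\eta(y,-z)=f_-(x,z)$. The two definitions of $A$ agree, and $\deg A$ is the number of atoms. At a zero $\lambda$ of $A$, identity (3.1) becomes the **coupling relation**
$$P(x,\lambda)=B(\lambda)e^{-x}f_+(x,\lambda). \tag{5.1}$$
For $\omega=c\delta_a$ we have $A=1-cz$ and $B(1/c)=2e^a$.

We need two inequalities for positive measures and $r>0$. If $\omega_1$ lies to the left of $\omega_2$, dropping the factor $\kappa\le1$ that links them gives
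$$A_{\omega_1+\omega_2}(-r)\le A_{\omega_1}(-r)A_{\omega_2}(-r). \tag{5.2}$$
If $\omega\ge0$ is supported in $[x,\infty)$, then
$$A(-r)=1+r\int f_+(s,-r)\,d\omega(s)\le(1+r\|\omega\|)f_+(x,-r). \tag{5.3}$$

For any finite $\omega$, split $|\omega|$ into a compactly supported part and two tails of total mass less than $\varepsilon$. Then (5.2), (5.3) and (2.1) give $A_{|\omega|}(-r)\le C_\varepsilon e^{2\varepsilon r}$. So $A$ and $f_\pm(x,\cdot)$ have exponential type zero.

We use Hadamard's theorem in the following form. An entire function of exponential type zero, equal to $1$ at $0$, whose zeros satisfy $\sum1/|\lambda|<\infty$, equals $\prod(1-z/\lambda)$.

**Lemma 4.** *Let $\omega$ satisfy (S).*

(i) *$A(z)=\prod_{c\in\mathcal C}(1-cz)$, with distinct nonzero real $c$ and $\sum|c|<\infty$.*

(ii) *For each positive $c\in\mathcal C$ there is $\beta_c\ne0$ such that $P(x,1/c)=\beta_ce^{-x}f_+(x,1/c)$ for all $x$.*

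(iii) *$A_{|\omega|}(-r)\le(1+r\|\omega\|)^2\prod_{c\in\mathcal C}(1+|c|r)$ for $r>0$.*

*Proof.* If $x_*$ is finite and $z>0$, then at $x=x_*$ we have $f_+(-z)\ge1$, $f_+'(-z)\le0$, $f_-(z)\ge1$ and $f_-'(z)\ge0$. Hence
$$P(x_*,z)\ge2\qquad(z>0). \tag{5.4}$$
This also holds for $x_*=-\infty$. If $x_*=+\infty$, then $A$ has no positive zeros.

*Finite support.* Choose $x_*$ finite and not an atom, and let $n_+$ be the number of positive atoms. By (F2), $f_+(x_*,\cdot)$ has zeros $0<\sigma_1<\dots<\sigma_{n_+}$. At $y=e^{-x_*}$ and $z=\sigma_k$,
$$2A(z)=\varphi''(z)\eta(-z)-\varphi'(z)\eta'(-z),\qquad\eta(-z)>0\ge\eta'(-z).$$
By (F2), $\varphi'$ and $\varphi''$ have the sign of $\partial_z\varphi$ there, which is $(-1)^k$. So $A(\sigma_k)$ has sign $(-1)^k$, and $A$ has zeros
$$0<\lambda_1<\sigma_1<\lambda_2<\dots<\lambda_{n_+}<\sigma_{n_+}. \tag{5.5}$$
By reflection, $A$ has one negative zero for each negative atom. This accounts for all its zeros.

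By (5.1), (5.4) and (5.5), $B(\lambda_k)$ has sign $(-1)^{k-1}$. We also have $\sum1/\sigma_k=\int\kappa(s-x_*)\,d\omega(s)\le\|\omega\|$. The bound $|A-1|\le e^{|z|\|\omega\|}-1$ gives $1/\lambda_1\le2\|\omega\|$. Hence $\sum1/\lambda_k\le3\|\omega\|$, and likewise for the negative zeros.

*General case.* Choose finitely supported $\omega_n\to\omega$ tightly, satisfying (S), with $\|\omega_n\|\le\|\omega\|$. If $\omega$ takes both signs, use the same $x_*$ for all $n$ and keep it free of atoms. By Hurwitz's theorem, the zeros of $A$ are real and $\sum1/|\lambda|<\infty$.

Let $\lambda>0$ be a zero of $A$, and let $\lambda^{(n)}\to\lambda$ be any zeros of $A_n$. Apply (5.1) at a point where $f_+(x,\lambda)\ne0$. It shows that $B_n(\lambda^{(n)})$ tends to a limit $\beta$ that depends only on $\omega$ and $\lambda$. This proves the relation in (ii), and $\beta\ne0$ by (5.4).

If $\lambda$ were a multiple zero, two consecutive zeros of $A_n$ would tend to it. The values of $B_n$ at them have opposite signs and both tend to $\beta\ne0$, which is impossible. Negative zeros are simple by reflection. Hadamard's theorem now gives (i).

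If $\omega$ has one sign, (iii) follows from (i). Otherwise, (5.5) and Hurwitz's theorem show that the zeros of $f_+(x_*,\cdot)$ are positive, and that it has no more zeros than $A$ in any interval $(0,r]$. By Hadamard's theorem,
$$f_+(x_*,-r)\le\prod_{c>0}(1+cr).$$
The reflected estimate holds for $f_-(x_*,r)$. Split $|\omega|$ at $x_*$ and apply (5.2), (5.3) and its reflection to obtain (iii). ∎

For $c=1/\lambda>0$, the **norming constant** is
$$b_c=-\frac{\beta_c}{2\lambda\,\partial_zA(\lambda)} .$$
For positive measures of finite support these are the weights $b_j$ of (F1). Their positivity in general follows from the proof of Lemma 6.

## 6. Proofs of Theorem B and Corollary C

For earlier results on global weak solutions see [ELY]. We include a construction because we need the evolution of the spectral data.

**Lemma 5.** *For $\omega_0$ as in Theorem B, there is a unique solution for $t\ge0$. Its momentum $\omega(t)$ satisfies (S), and*
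$$\|\omega(t)\|\le\|\omega_0\|,\qquad A_{\omega(t)}=A_{\omega_0},\qquad\beta_c(t)=\beta_ce^{ct}\quad(c>0).$$
*If $\omega_0\ge0$, this holds for all $t\in\mathbb R$.*

*Proof.* Given two solutions, let $d$ be their difference and $w$ their mean. Then
$$d_t+(wd)_x+\tfrac32\,\partial_x\big(e^{-|x|}*(wd)\big)=0 .$$
Hence $\frac{d}{dt}\|d\|_2^2\le C\|w\|_{W^{1,\infty}}\|d\|_2^2$, which gives uniqueness.

A measure $\sum\omega_k\delta_{x_k}$ with $x_1<\dots<x_n$ gives a solution when
$$\dot x_k=\sum_i\omega_ie^{-|x_k-x_i|},\qquad\dot\omega_k=2\omega_k\sum_i\omega_i\operatorname{sgn}(x_k-x_i)e^{-|x_k-x_i|}.$$
By [LS, Proposition 2.9],
$$A_t=0,\qquad B_t=B/z-2A\sum_k\omega_ke^{x_k}.$$
These identities are polynomial in the amplitudes, so they hold for amplitudes of either sign. At a zero of $A$ they give $B(\lambda,t)=B(\lambda,0)e^{t/\lambda}$.

The amplitudes keep their signs, and their sum is conserved. Under (S), the sum of the positive amplitudes has derivative
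$$2\sum_{\omega_k>0>\omega_i}\omega_k\omega_ie^{-|x_k-x_i|}\le0 .$$
So $\sum|\omega_k|$ is nonincreasing. The top coefficient of $A$ is $\pm\prod\omega_k\prod\kappa(x_{k+1}-x_k)$, and its conservation excludes collisions. The solution therefore exists for all $t\ge0$. If all amplitudes are positive, it exists for all real $t$.

Apply this to the approximations $\omega_n$ in the proof of Lemma 4. The solutions $u_n$ are uniformly bounded, uniformly Lipschitz, and bounded in $L^2$. A subsequence converges locally uniformly to a solution $u$.

The bounds $|\dot x_k|\le\|\omega_0\|$ and $|\dot\omega_k|\le2\|\omega_0\||\omega_k|$ show that $\omega_n(t)\to\omega(t)$ tightly for each fixed $t$. Condition (S) is preserved under vague limits. The remaining assertions follow by passing to the limit, using (5.1). ∎

**Lemma 6.** *Let $c\in\mathcal C$ be positive. As $t\to\infty$, the measure $\omega(t)$ translated to the left by $ct$ converges vaguely to $c\delta_{a_c}$, with $a_c$ given by (1.3).*

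*Proof.* Let $t_n\to\infty$, and let $\omega_n$ now denote the translated measures. Pass to a subsequence along which $\omega_n\to\omega_\infty$ and $|\omega_n|\to\varrho$ vaguely. The limit $\omega_\infty$ satisfies (S). It suffices to identify it.

*Factorization.* Choose $\ell_n\to\infty$ so slowly that $|\omega_n|([-2\ell_n,2\ell_n])\to\varrho(\mathbb R)$. Then $\omega_n|_{[-\ell_n,\ell_n]}\to\omega_\infty$ tightly, and the mass in $\ell_n<|x|\le2\ell_n$ tends to zero.

By Montel's theorem, we may assume that the functions $A$ of the parts in $x<-2\ell_n$ and $x>2\ell_n$ converge to entire functions $A_L$ and $A_R$. In the defining series, every factor $\kappa$ linking different parts tends to $1$, and its derivative tends to $0$. Therefore
$$A=A_LA_\infty A_R,\qquad f_{+,n}\to A_Rf_{+,\infty},\qquad f_{-,n}\to A_Lf_{-,\infty},$$
$$P_n(x,z)\to A_R(-z)A_L(z)P_\infty(x,z).$$
The zeros of $A$ are simple, so each belongs to exactly one of the three factors.

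*Distribution of the zeros.* For $c'=1/\lambda'>0$ in $\mathcal C$, Lemma 5 gives
$$P_n(x,\lambda')=\beta_{c'}\,e^{(c'-c)t_n}e^{-x}f_{+,n}(x,\lambda'). \tag{6.1}$$
The left side is bounded, and $f_{\pm,\infty}(\cdot,z)$ never vanishes identically. There are four cases.

1. If $c'>c$, then (6.1) forces $f_{+,n}(x,\lambda')\to0$. So $A_R(\lambda')=0$.

2. If $c'<0$, the reflected relation gives $|f_{-,n}(x,1/c')|\le Ce^{-x+(c'-c)t_n}\to0$. So $A_L(1/c')=0$. Consequently $A_R$ and $A_\infty$ have no negative zeros.

3. If $0<c'<c$, then (6.1) gives $A_R(-\lambda')A_L(\lambda')P_\infty(x,\lambda')=0$ for all $x$. By case 2, both $A_R(-\lambda')$ and $P_\infty(-\infty,\lambda')=2A_\infty(-\lambda')$ are nonzero. So $A_L(\lambda')=0$.

4. At $\lambda=1/c$, relation (6.1) gives
$$A_R(-\lambda)A_L(\lambda)P_\infty(x,\lambda)=\beta_cA_R(\lambda)e^{-x}f_{+,\infty}(x,\lambda). \tag{6.2}$$
If one of $A_L(\lambda)$ and $A_R(\lambda)$ vanished, so would the other. This contradicts simplicity. So $A_\infty(\lambda)=0$.

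*The profile.* Lemma 4(i), applied to $\omega_\infty$, now gives $A_\infty=1-cz$. By Lemma 4(iii), $A_{|\omega_\infty|}$ is a polynomial. Its $p$th coefficient is nonzero whenever the support has at least $p$ points, so the support is finite. Since $\deg A_\infty=1$, we conclude that $\omega_\infty=c\delta_a$ for some $a$.

*The phase.* Lemma 4(iii), applied to $\omega_n$, gives
$$|A_R(z)|\le(1+|z|\|\omega_0\|)^2\prod_{c'\in\mathcal C}(1+|c'z|).$$
So $A_R$ has exponential type zero, and $A_R(z)=\prod_{c'>c}(1-c'z)$.

Insert $P_\infty(x,\lambda)=2e^{a-x}f_{+,\infty}(x,\lambda)$ and $-\lambda\,\partial_zA(\lambda)=A_L(\lambda)A_R(\lambda)$ into (6.2). The result is
$$e^a=b_c\,\frac{A_R(\lambda)^2}{A_R(-\lambda)},$$
which is (1.3). The limit is therefore independent of the subsequence. ∎

By reflection, Lemma 6 also gives the limit for $c<0$. If $\omega_0\ge0$ and $t\to-\infty$, case 2 is absent and cases 1 and 3 are interchanged. This gives the product over $c'<c$.

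**Proof of Theorem B.** It remains to show that nothing else survives. Let
$$h(x)=1-\kappa(|x|)=2e^{-|x|}-e^{-2|x|},\qquad Q(\rho)=\iint h(x-x')\,d\rho(x)\,d\rho(x').$$
Comparing the coefficients of $z$ and $z^2$ in $A_{\omega(t)}=\prod(1-cz)$ gives $Q(\omega(t))=\sum c^2$.

Put $X_c=ct+a_c$ and $\rho_t=\omega(t)-\sum c\,\delta_{X_c}$. Then
$$Q(\rho_t)=\sum_cc^2-2\sum_cc\int h(x-X_c)\,d\omega(t)+\sum_{c,c'}cc'\,h(X_c-X_{c'}).$$
By Lemma 6, the integral tends to $c$. For $c\ne c'$ we have $h(X_c-X_{c'})\to0$. Since $\sum|c|<\infty$, dominated convergence gives $Q(\rho_t)\to0$.

The Fourier transform of $h$ is $12/((1+k^2)(4+k^2))$, and that of $e^{-|x|}$ is $2/(1+k^2)$. Hence $Q(\rho_t)$ is comparable to $\|e^{-|x|}*\rho_t\|_{L^2}^2$, so the remainder tends to zero in $L^2$. Since $\|\rho_t\|$ is bounded, the remainder is bounded in every $H^s$ with $s<3/2$. Interpolation completes the proof. ∎

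**Proof of Corollary C.** Under $y=e^{-x}$ and $d\omega_0=y\,d\nu$, the measures in question correspond to the strings with $L=\infty$, $\nu(\{0\})=0$ and $\int y\,d\nu<\infty$.

Approximate $\omega_0$ tightly by finitely supported positive measures whose strings also converge. The proof of Lemma 4 shows that their eigenvalues and weights converge to $1/c$ and $b_c$. By Theorem A, the Weyl function of the string of $\omega_0$ is therefore
$$m(z)=\sum_{c\in\mathcal C}\frac{b_c}{c^{-1}-z}.$$
Hence $\sum cb_c<\infty$, and the data determine $\omega_0$.

Conversely, given admissible data, this formula defines a Stieltjes function. Its string has $L=\infty$ and $\nu(\{0\})=0$. It is the limit of the finite strings of the partial sums, which satisfy $\int y\,d\nu_n\le\sum c$. So $\int y\,d\nu<\infty$, which proves surjectivity.

Finally, the outgoing train determines the pairs $(c,a_c)$, and (1.3) recovers the $b_c$. ∎
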